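\documentclass[11pt]{amsart}
\usepackage{amssymb}

\title[A priori estimates for analytic metrics]{A priori estimates for the Yamabe problem on real-analytic manifolds of any dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{definition}[thm]{Definition}
\numberwithin{equation}{section}

\def\R{\mathbb{R}}
\def\e{\varepsilon}
\def\ls{\lesssim}
\def\gs{\gtrsim}
\def\V{\mathcal V}
\def\cG{\mathcal G}
\def\cS{\mathcal S}
\def\cD{\mathcal D}
\def\cH{\mathcal H}
\def\fs{\mathfrak s}
\def\fB{\mathfrak B}
\def\spl{{\rm split}}
\def\dv{\operatorname{div}}
\def\dist{\operatorname{dist}}

\begin{document}

\begin{abstract}
We prove a priori estimates for the solutions to the Yamabe equation, and to its subcritical approximations, on every closed real-analytic Riemannian manifold of positive Yamabe quotient other than the conformal sphere. No assumption is made on the dimension, the Weyl tensor or the energy. Thus Schoen's compactness conjecture, which fails for smooth metrics when $n\ge25$, holds for analytic metrics in all dimensions.
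\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $(M^n,g)$, $n\ge3$, be a closed connected Riemannian manifold, and let $L_g=\Delta_g-c(n)R_g$, $c(n)=\frac{n-2}{4(n-1)}$, be its conformal Laplacian. When the Yamabe quotient is positive, the metrics $u^{4/(n-2)}g$ of constant scalar curvature correspond, up to scaling, to the solutions of
\begin{equation}\label{eq}
L_gu+u^q=0,\qquad u>0,
\end{equation}
with $q=\frac{n+2}{n-2}$. A solution exists by the work of Yamabe, Trudinger, Aubin and Schoen (see \cite{LP}).

Schoen conjectured that the set of all solutions is compact unless $M$ is the conformal sphere, and he proved this in the locally conformally flat case \cite{S}. The conjecture was then verified for $n=3$ by Li and Zhu \cite{LZhu}, for $n\le5$ by Druet \cite{D}, for $n\le7$ by Marques \cite{M1} and by Li and Zhang \cite{LZ}, for $n\le11$ by Li and Zhang \cite{LZ}, and for $n\le24$ by Khuri, Marques and Schoen \cite{KMS}. These results use the Positive Mass Theorem, which Brendle and Wang \cite{BW} have now proved in all dimensions.

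For $n\ge25$ the conjecture is false, by the examples of Brendle \cite{B2} and of Brendle and Marques \cite{BM}. Gong and Li \cite{GL} showed that even the volumes can be unbounded. Outside the locally conformally flat case, compactness is known in these dimensions when the Weyl tensor has no zero of order at least $6$, $4$ or $2$, according as $25\le n\le29$, $30\le n\le51$ or $n\ge52$ (see \cite{LZ,KMS,M2}). Gong, Li and Matos \cite{GLM}, completing the examples of Marques \cite{M2}, recently proved that these thresholds are optimal for smooth metrics.

The counterexamples are made by inserting infinitely many perturbations into shrinking balls, so none of them is analytic. Our main result is that this cannot be avoided.

\begin{thm}\label{main}
Let $(M^n,g)$, $n\ge3$, be a closed connected real-analytic Riemannian manifold with positive Yamabe quotient, not conformally diffeomorphic to the standard sphere. Given $\epsilon>0$ and $0<\alpha_0<1$, there is $C>0$ such that every solution of \eqref{eq} with $1+\epsilon\le q\le\frac{n+2}{n-2}$ satisfies
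$$
C^{-1}\le u\le C,\qquad \|u\|_{C^{2,\alpha_0}(M)}\le C .
$$
\end{thm}

This is the estimate of \cite{M1} with no restriction on $n$. It is new for $n\ge25$, where ``analytic'' cannot be replaced by ``smooth''. By Schoen's argument \cite{S}, it implies as in \cite{M1} that the total Leray--Schauder degree of the solutions is $-1$.

The usual reduction to isolated simple blowup points is not available here. It depends on the sign of the Pohozaev quadratic form of \cite{KMS}, which is indefinite for $n\ge25$. We must therefore allow any number of bubbles, in clusters and towers. The idea is to move the bubbles as well as dilate them. Resolution of singularities and the Lipschitz selection theorem of Fefferman and Shvartsman \cite{FS} give a vector field along which each Taylor coefficient $H$ of the conformal structure grows at the rate $\log(1/|H|)$, while a distance $d$ grows at most at the rate $\log(1/d)$ (Section~\ref{sfield}). If a bubble of size $\e$ follows this field and dilates at the rate $\log(1/\e)$, then its own energy and its interactions change in the same direction (Sections~\ref{sone}--\ref{ssym}). A solution cannot be stationary under such a motion (Sections~\ref{sglobal}--\ref{scomp}).

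The vector field is in the spirit of the {\L}ojasiewicz inequality and of Mostowski's Lipschitz stratifications \cite{Mo}. The part of the solution that does not resemble a bubble is moved by a form of continuous Steiner symmetrization, an idea taken from \cite{Br,CHVY}. Section~\ref{sone} combines the Pohozaev identity with the mass as in \cite{S,M1,KMS}, and its coercivity estimate is a counterpart of one due to Brendle \cite{B1}.

We use the Positive Mass Theorem in the following form: \emph{a complete scalar-flat manifold with one end, asymptotically flat of order greater than $\frac{n-2}2$, has positive mass unless it is Euclidean.} It is due to Schoen and Yau for $n\le7$ and to Witten in the spin case. In general it follows from \cite{BW} by the standard density and rigidity arguments (see \cite{LP}).

\medskip
{\bf Notation.} By \cite{M1} we may assume $n\ge8$. We put
$$
\kappa=\tfrac{n-2}2,\qquad p=\tfrac{n+2}{n-2},\qquad \alpha=\tfrac1{4n},\qquad \ell(t)=\log(1/t),
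$$
with $t\ell(t)=0$ at $t=0$. We write $a\ls b$ for $a\le Cb$, and $c$ denotes small positive constants and exponents. Constants depend only on $(M,g)$ unless we say otherwise. Until Section~\ref{scomp}, $u$ solves \eqref{eq} with $q=p$.

\section{A Pohozaev-type identity}\label{spoh}

The identity of this section lets each level set of $u$ move with its own velocity.

Let $G>0$ be the Green function of $-L_g$, and write $d=d(x,y)$. Then $G=((n-2)|S^{n-1}|)^{-1}d^{2-n}+O(d^{4-n})$, and this expansion can be differentiated. On a ball $B$ of radius $t$ we have $u\gs t^{2-n}\int_Bu^p$. Raising this to the power $p$ and integrating gives the first of the following bounds, which implies the others:
\begin{equation}\label{univ}
\int_{B(x,t)}u^p\ls t^\kappa,\qquad \int_{d\ge t}Gu^p\,dv(y)\ls t^{-\kappa},\qquad t^{-n}\int_{B(x,t)}u\ls t^{-\kappa}.
\end{equation}

We work on the subgraph $\Sigma=\{(x,s):0<s<u(x)\}$, with the measure $d\zeta=dv_g(x)\,d(s^p)$. For points $\zeta=(x,s)$ and $\zeta'=(y,s')$ of $\Sigma$ we always write
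$$
r=s^{-1/\kappa},\qquad r'=(s')^{-1/\kappa},\qquad \bar r=\max(r,r'),\qquad \sigma=\max(\bar r,d).
$$
The potential of $Z\subset\Sigma$ is $v_Z(x)=\int_ZG(x,y)\,d\zeta'$. Thus $v_\Sigma=u$.

Fix a chart. For $e\in S^{n-1}$, let $I=I(\zeta,e)$ be the component of $\{u>s\}\cap(x+\R e)$ containing $x$, and let $m$ be its midpoint. By polar coordinates and \eqref{univ}, the set of $e$ with $|I|>Kr$ has measure $\ls(Kr)^{\kappa-n}s^{-p}=K^{-(n+2)/2}$. Hence
\begin{equation}\label{mom}
\int|I|^k\,de\ls r^k\qquad\text{for }0\le k\le\tfrac{n+1}2 .
\end{equation}

\begin{definition}
A {\rm variation} $\V=(X,w,\lambda)$ consists of a vector field $X(x,s)$ that is Lipschitz in $x$, a weight $w(\zeta,e)$ that is Lipschitz along each interval $I$ and vanishes if $I$ reaches the boundary of the chart, and a function $\lambda(x,s)$ of locally bounded variation in $s$. We put
$$
V=X+\int w\,(x-m)\,de,\qquad \dv\V=\dv_gX+\int\dv_g\big(w\,(x-m)\big)\,de,
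$$
where the last divergence is computed along $I$. With $\dot\lambda=-r\partial_r\lambda$, we also put
\begin{gather*}
k(\zeta,\zeta')=V\cdot\nabla_xG+\kappa\lambda G,\qquad l=(\dv\V-n\lambda-\dot\lambda)(u-s),\\
P_Z(\V)=\iint_{Z\times Z}k+\int_Zl=\int_Z(V\cdot\nabla v_Z+\kappa\lambda v_Z+l)\,d\zeta .
\end{gather*}
\end{definition}

We write $k'=k(\zeta',\zeta)$.

\begin{lem}\label{poh}
If $\V$ has compact support in the chart, then $P_\Sigma(\V)=0$.
\end{lem}

\begin{proof}
The function $u-s$ vanishes on the boundary of $\{u>s\}$ and at the ends of each interval. Integrating by parts,
\begin{equation}\label{level}
\int_{\{u>s\}}\big(V\cdot\nabla u+(u-s)\dv\V\big)\,dv_g=0\qquad\text{for each }s.
\end{equation}
Now integrate in $s$ and use
\begin{equation}\label{exact}
\big((n\lambda+\dot\lambda)(u-s)-\kappa\lambda u\big)\,d(s^p)=d\big(\kappa p\,\lambda s^p(u-s)\big). \qedhere
\end{equation}
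\end{proof}

The weight $w$ produces terms of the following kind. Let $\omega$ be a function of $e$, $s$, $s'$ and the parallel intervals $I,I'$ through $\zeta,\zeta'$. Define
$$
\fs[\omega](\zeta,\zeta')=\int\omega\,\frac{\langle m-m',\hat e\rangle\langle x-y,\hat e\rangle}{|S^{n-1}|\,|x-y|^n}\,
\frac{\sqrt g(m)\sqrt g(m')}{\sqrt g(x)\sqrt g(y)}\,de ,
$$
where $\hat e=e/|e|$ and products and norms are those of $g(m)$. The next lemma, which is the mechanism of continuous Steiner symmetrization, shows that $\iint_{\Sigma\times\Sigma}\fs[\omega]\ge0$ if $\omega\ge0$.

\begin{lem}\label{steiner}
With $a=\langle m-m',\hat e\rangle$, we have
$$
\int_I\int_{I'}\frac{a\,\langle x-y,\hat e\rangle}{|x-y|^n}\ \ge\ \frac{a^2\,|I|\,|I'|}{\operatorname{diam}(I\cup I')^n}.
$$
\end{lem}

\begin{proof}
Assume $a\ge0$, and let $b$ be the distance between the two lines. The variable $t=\langle x-y,\hat e\rangle$ has density $f(t-a)$, where $f$ is even, nonincreasing on $[0,\infty)$, and of integral $|I||I'|$. The left side equals $a\int_0^\infty t(t^2+b^2)^{-n/2}(f(t-a)-f(t+a))\,dt$. The integrand is nonnegative, $t^2+b^2\le\operatorname{diam}(I\cup I')^2$ on its support, and $\int_0^\infty t(f(t-a)-f(t+a))\,dt=a|I||I'|$.
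\end{proof}

\section{Conformal normal form and logarithmic vector fields}\label{sfield}

This is the only section in which analyticity is used.

For $b\in M$ and a local diffeomorphism $\Phi_b:T_bM\to M$, write $\Phi_b^*g=\phi_b^{4/(n-2)}e^{h_b}$ with $h_b$ trace-free. If $\Phi_b=\exp_b$, then $h_b=O(|x|^2)$. Let $\cD$ be the conformal Killing operator. Composing $\Phi_b$ with ${\rm id}+Y$, where $Y$ is a homogeneous polynomial field of degree $j+1$, adds $\cD Y$ to the Taylor term of $h_b$ of degree $j$ and preserves the lower terms. For $2\le j\le\kappa$ in turn, choose the $Y$ of least norm that makes this term, $H_j(b)$, orthogonal to the image of $\cD$. This fixes $\Phi_b$, and the $H_j$ are analytic tensor fields on $M$.

With $H=\sum_jH_j(b)$, every vector field $Y$ satisfies
\begin{equation}\label{korn}
t^{-n}\int_{t<|x|<2t}|H-\cD Y|^2\gs\sum_j|H_j(b)|^2t^{2j}.
\end{equation}
Indeed, by scaling and finite dimensionality it suffices to show that $H=0$ if $\cD Y_i\to H$ on an annulus. Since $\nabla^3Y$ is a linear function of $\nabla^2\cD Y$, the $Y_i$ converge as distributions, modulo quadratic fields, to a polynomial field. So $H$ is the image under $\cD$ of a polynomial field, and $H=0$.

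We fix a finite analytic atlas with analytic orthonormal frames, and regard the $H_j$ as vector-valued functions. When working near a point $\xi$, we make an affine change of coordinates so that $\xi=0$ and $g_{ij}(0)=\delta_{ij}$.

\begin{prop}\label{field}
To each $\xi\in M$ one can attach numbers $\rho_1(\xi),\dots,\rho_n(\xi)\in[0,1]$ with the following property. Call $(\xi,\rho,\Lambda)$ {\rm admissible} if $\rho$ is small, $1\le\Lambda\le2L$ where $L=\ell(\rho)$, and no $\rho_k(\xi)$ lies in $(\rho^2,e^{-\Lambda})$. For an admissible triple there are vector fields $X_r$ and symmetric matrices $Q_r$ on $B_{4\rho}$, $0<r\le\rho$, locally Lipschitz in $(x,r)$, such that
\begin{enumerate}
\item $0\le Q_r\le\ell(r)$ and $r|\nabla_{x,r}Q_r|\ls1$;
\item $|\nabla X_r-Q_r|+|\partial_rX_r|\ls\Lambda$ and $|X_r-Lx|\ls\Lambda\rho$;
\item $X_r(x)$ is within $C\Lambda r$ of a vector $Y$ such that, at $x$ and for all $j$,
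$$|Y\cdot\nabla H_j-\ell(|H_j|)H_j|\ls\Lambda|H_j|.$$
\end{enumerate}
\end{prop}

It is essential that the coefficient of $\ell(r)$ in (1) is exactly $1$. The proof uses two known theorems.

\emph{Resolution of singularities} (Hironaka; see \cite[Section 4]{BiM}). Given finitely many nonzero analytic functions on a connected analytic manifold, there is a proper surjective analytic map $\pi$ from another analytic manifold such that, in suitable local coordinates, all their pullbacks are monomials times nonvanishing functions.

\emph{Lipschitz selection} (\cite[Theorem 1.1]{FS}). Let a nonempty compact convex subset of $\R^n$ be assigned to each point of a metric space. If there is a $\Lambda$-Lipschitz selection over every set of at most $2^n$ points, then there is a $C(n)\Lambda$-Lipschitz selection over the whole space.

\begin{proof}[Proof of Proposition \ref{field}]
Call a vector field $f$ on a subset of the chart \emph{$\Lambda$-logarithmic} if
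$$
|f(x)-f(y)-\ell(|x-y|)(x-y)|\le\Lambda|x-y|,\qquad |f\cdot\nabla H_j-\ell(|H_j|)H_j|\le\Lambda|H_j|
$$
there. Call it \emph{$\Lambda$-tame} if the same holds without the terms containing $\ell$. The difference of two logarithmic fields is tame.

\smallskip
{\bf Claim 1:} For each $N$ there is $C$ such that, for all $\Lambda\ge1$, every set of $N$ points carries a $C\Lambda$-logarithmic field with $|f|\le C\Lambda e^{-\Lambda}$.

On the $N$-fold product of a slightly larger chart, resolve the nonzero components of all $x_a-x_b$ and $H_j(x_a)$. By properness, finitely many bounded coordinate systems $(y_i)$ suffice. In each of them let
$$
\mathsf D=\sum_{|y_i|<e^{-\Lambda}}y_i\,\ell(|y_i|)\,\partial_{y_i}.
$$
If $\varphi$ is a monomial times a unit, then $\mathsf D\varphi=\varphi\,\ell(|\varphi|)+O(\Lambda|\varphi|)$. The same holds for a vector $\varphi$ of such functions, since $|\varphi_i|\log(|\varphi|/|\varphi_i|)\le|\varphi|$. Take $(f(x_a))_a=d\pi(\mathsf D)$ at any preimage of $(x_a)_a$.

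\smallskip
{\bf Claim 2:} The $\rho_k(\xi)$ can be chosen so that the following holds for admissible triples. For each $x\in B_{C\rho}$ there is a vector $f(x)=Lx+O(\Lambda\rho)$ which extends to a $C\Lambda$-logarithmic field on any $2^n+2$ further points.

Let $N=(n+1)(2^n+2)+1$. By Claim 1 and Helly's theorem, for each $\Lambda\ge1$ there is a vector $v_\Lambda$ at $\xi$, with $|v_\Lambda|\ls\Lambda e^{-\Lambda}$, that extends to a $C\Lambda$-logarithmic field on any $N$ further points. Let $\mathcal K$ be the set of vectors at $\xi$ of norm at most $1$ that extend in this way to $1$-tame fields. It is compact, convex and symmetric. Let $\rho_k$ be the semi-axes of its John ellipsoid.

Since $v_1-v_\Lambda\in C\Lambda\mathcal K$, the component of $v_1$ along the $k$-th axis is $\ls\Lambda(\rho_k+e^{-\Lambda})$ for all $\Lambda\ge1$. Hence it is $\ls\rho_k(1+\ell(\rho_k))$. For an admissible triple, the components with $\rho_k\ge e^{-\Lambda}$ add up to an element of $C\Lambda\mathcal K$, and the others are $O(\rho)$. Subtracting the former, we get a vector of norm $\ls\rho$ at $\xi$ that extends to a $C\Lambda$-logarithmic field on any $N$ points. On $B_{C\rho}$ such an extension is $Lx+O(\Lambda\rho)$. Helly's theorem now gives $f(x)$.

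\smallskip
Let $E(x)$ be the set of values at $x$ of the $1$-tame fields on $B_{C\rho}$ that are bounded by $\rho$. It is compact, convex and symmetric, and $x\mapsto E(x)$ is $1$-Lipschitz in the Hausdorff distance. Let $\mathbb B$ be the unit ball.

\smallskip
{\bf Claim 3:} $f(x)-f(y)-\ell(|x-y|)(x-y)\in C\Lambda\,(E(x)+|x-y|\mathbb B)$.

Given $2^n$ points, extend $f(x)$ and $f(y)$ separately to these points and to $x,y$. The difference of the extensions is $C\Lambda$-tame and bounded by $C\Lambda\rho$. Its value at $x$ is within $C\Lambda|x-y|$ of the vector in the claim. Apart from the Lipschitz bound, these are convex conditions at single points. The selection theorem gives such a field on all of $B_{C\rho}$, which proves the claim.

\smallskip
{\bf Claim 4:} There is a $C$-Lipschitz field of symmetric matrices $S(x)\ge0$ with $cE(x)\subset S(x)\mathbb B\subset CE(x)$.

For a compact convex symmetric set $E$ with support function $h_E$, and a standard Gaussian vector $z$, put
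$$
\mathsf S(E)=\mathbb E\,\nabla^2h_E(z)=\mathbb E\,[\nabla h_E(z)\otimes z]=\mathbb E\,[h_E(z)(z\otimes z-{\rm Id})].
$$
The first expression shows that $\mathsf S(E)\ge0$ has rank $\dim E$. The second shows that $\mathsf S(E)\mathbb B\subset CE$, and the third that $\mathsf S$ is Lipschitz. Let $t_k$ be the least $t$ such that $E$ lies within distance $t$ of a subspace of dimension $k-1$. It is Lipschitz in $E$ and comparable to the $k$-th largest semi-axis. The set $E\cap t_k\mathbb B$ is Lipschitz in $E$ and contains a $k$-dimensional ball of radius $ct_k$. By scaling and compactness, the $k$-th eigenvalue of $\mathsf S(E\cap t_k\mathbb B)$ is $\gs t_k$. So $S=\sum_k\mathsf S(E\cap t_k\mathbb B)$ satisfies $S\mathbb B\subset CE$, and these two sets have comparable volumes in the span of $E$. The claim follows.

\smallskip
For dyadic $t$, let $f_t$ be the multilinear interpolation of $f$ on $t\mathbb Z^n$. Interpolation reproduces affine maps, so Claims 3 and 4 give
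\begin{equation}\label{interp}
f_t(x)-f(x),\ \ t\,(\nabla f_t(x)-\ell(t))e\ \in\ C\Lambda\,(S(x)+t)\mathbb B\qquad(|e|=1).
\end{equation}
Choose $\psi\in C_c^\infty(\frac12,2)$ with $\sum_t\psi(a/t)=1$ for $a>0$, and define
$$
X_r=\sum_t\psi\Big(\frac{S+r}t\Big)f_t,\qquad Q_r=-\log(S+r).
$$
Then (1) is clear. Fix $x$ and a basis in which $S(x)+r$ is diagonal, with entries $a_k$. Only terms with $t\sim a_k$ contribute to the $k$-th component of $X_r$. So \eqref{interp} gives $X_r-f\in C\Lambda(S+r)\mathbb B$, which implies (3) and the second part of (2). Next,
$$
\nabla X_r=\sum_t\psi\Big(\frac{S+r}t\Big)\nabla f_t+\sum_t\nabla\Big[\psi\Big(\frac{S+r}t\Big)\Big](f_t-f(x)).
$$
The first sum is $Q_r+O(\Lambda)$ by \eqref{interp}. In the second, the $(i,k)$ entry of the differentiated matrix is $\nabla S_{ik}$ times the divided difference of $\psi(\cdot/t)$ at $a_i,a_k$. This is $O(1/(t+a_k))$, and it vanishes unless $t\sim a_i$ or $t\sim a_k$. So the second sum is $O(\Lambda)$. The same computation bounds $\partial_rX_r$.
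\end{proof}

\section{Estimates for a single bubble}\label{sone}

We now compute the effect of such a field on one approximate bubble.

Let $U=(n(n-2))^{\kappa/2}(1+|x|^2)^{-\kappa}$, which solves $-\Delta U=U^p$. Its translates and dilates are called \emph{bubbles}. Put $U_{b,\e}=\e^{-\kappa}U(d(b,\cdot)/\e)$ and
$$
F(b,\e)=\e^{n-2}+\sum_{2\le j<\kappa}|H_j(b)|^2\e^{2j}+|H_\kappa(b)|^2\e^{n-2}\ell(\e),
$$
where the last term is present only for even $n$. For a vector $Y$, a number $\lambda$ and a skew-symmetric matrix $\Omega$, define near $b$ the vector field
$$
\Xi(Y,\lambda,\Omega)=\frac{\partial}{\partial\tau}\Big|_{\tau=0}\Phi_{b+\tau Y}\circ e^{\tau(\lambda+\Omega)}\circ\Phi_b^{-1}.
$$
We regard it as the variation $(\Xi,0,\frac1n\dv\Xi)$, for which $l=0$. Since $\mathcal L_\Xi g$ is a multiple of $g$ at $b$, the expansion of $G$ gives
\begin{equation}\label{crude}
|k+k'|\ls(|Y|+|\lambda|+|\Omega|)\,(d(b,x)+d(b,y))\,G .
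\end{equation}

\begin{prop}\label{one}
Let $0\le\mu\ls U_{\xi,t}^p$ be supported in $B(\xi,t^c)$, with $t$ and $\|\mu-U_{\xi,t}^p\|_{L^{2n/(n+2)}}$ small. Put
$$
v=G\mu,\qquad \vartheta=\|(t+d(\xi,\cdot))(\mu-v^p)\|_{L^2},\qquad P(\Xi)=\int\mu\,\big(\Xi v+\tfrac\kappa n\,v\dv\Xi\big).
$$
There is $(b,\e)$, with $d(b,\xi)/t$ and $\e/t-1$ small, such that $\|v-U_{b,\e}\|_{H^1}\ls\vartheta+\e$ and, with $F=F(b,\e)$ and $\ell=\ell(\e)$:
\begin{enumerate}
\item[(a)] $|P(\Xi(0,\lambda,\Omega))|\ls(|\lambda|+|\Omega|)(F+\vartheta^2)$;
\item[(b)] if $|Y|\le1$ and $|Y\cdot\nabla H_j-\ell(|H_j|)H_j|\le\eta_0\ell|H_j|$ at $b$ for all $j$, where $\eta_0$ is a small constant, then
$$P(\Xi(Y,\ell,0))\ge c\,\ell F-C\ell\vartheta^2 .$$
\end{enumerate}
\end{prop}

\begin{proof}
Let $\bar U_{b,\e}$ equal $\phi_b^{-1}\e^{-\kappa}U(x/\e)$ times a fixed cutoff, in the coordinates $\Phi_b$. Choose $(b,\e)$ so that $\bar U_{b,\e}$ is closest to $v$ in the energy norm. Since $P$ is conformally invariant, we may work with the metric $\hat g=e^h$, $h=h_b$, on a ball $B$ of small radius $r_0$. We write $v$ for $\phi_bv$ and $U$ for $\e^{-\kappa}U(x/\e)$, and we put $\varphi=v-U$. Let
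$$
|\varphi|_2=\sum_{i\le2}(\e+|x|)^i|\nabla^i\varphi|,\qquad \|\varphi\|^2=\int_B(\e+|x|)^{-2}|\varphi|_2^2 .
$$
Direct integration gives $\|UH\|^2\ls F$ and $\|U(h-H)\|^2\ls r_0\e^{n-2}$. Hence $\bar U_{b,\e}$ solves the equation up to an error $O(\sqrt F)$ in the norm defining $\vartheta$. This norm dominates the $H^{-1}$ norm, by Hardy's inequality. The nondegeneracy of the bubble \cite{BE} and elliptic estimates on dyadic annuli give the asserted $H^1$ bound, as well as $\|\varphi\|\ls\sqrt F+\vartheta$.

Let $T$ be $v^2$ times the trace-free Ricci tensor of $v^{4/(n-2)}\hat g$. It is the trace-free part of
$$
v^2{\rm Ric}_{\hat g}-2v\nabla^2v+\tfrac{2n}{n-2}\,dv\otimes dv .
$$
It vanishes when $h=0$ and $\varphi=0$. So it equals its linearization $T_1(h,\varphi)$ up to $O((\e+|x|)^{-2}(|\varphi|_2^2+|Uh|_2^2))$. The contracted Bianchi identity gives the Pohozaev identity
$$
c(n)^{-1}P(\Xi)=\frac12\int_B\langle T,\mathcal L_\Xi\hat g\rangle-\int_{\partial B}T(\Xi,\nu).
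$$
The trace-free part of $\mathcal L_\Xi\hat g$ is the derivative of $e^h$ in the direction
$$
\dot h=Y\cdot\nabla_bh_b+\lambda\,x\cdot\nabla h+\mathcal L_{\Omega x}h .
$$
With $A_0=|Y|+|\lambda|+|\Omega|$ we have $|\dot h|\ls A_0|x|^2$. Therefore
\begin{equation}\label{expand}
c(n)^{-1}P(\Xi)=\frac12\int_B\langle T_1(h,\varphi),\dot h\rangle-\int_{\partial B}T(\Xi,\nu)+O\big(A_0r_0(F+\vartheta^2)\big).
\end{equation}
The first integral is $\ls(\sqrt F+\vartheta)\|U\dot h\|$, and the second is $O(A_0\e^{n-2})$ for fixed $r_0$. If $Y=0$ then $\|U\dot h\|\ls A_0\sqrt F$, and (a) follows.

In case (b), the term of degree $j$ in $\dot h$ is $\ell(\e^j|H_j|)H_j+O(\eta_0\ell|H_j|)$. Put $\beta=\ell(\sqrt F)$, which is comparable to $\ell$. Using $a\log(\sqrt F/a)\le\sqrt F$, we find
\begin{equation}\label{hdot}
\|U(\dot h-\beta H)\|\ls(\eta_0\ell+\log\ell+r_0^{1/2}\ell)\sqrt F .
\end{equation}
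In particular $|P|\ls\ell(F+\vartheta^2)$. So if (b) fails, there is a sequence along which $\e\to0$, $\eta_0\to0$, $\vartheta^2=o(F)$ and $P\le o(\ell F)$. We may assume that $b\to b_\infty$ and that $\e^{n-2}/F$ converges.

Since $F\gs|H_j|^2\e^{n-2}\ell$, the part of $\|UH\|^2$ outside any fixed ball is $o(F)$. By pigeonholing among many dyadic annuli, we can let $r_*\to0$ slowly, so that this remains true outside $B_{r_*}$ and the part of $\|\varphi\|^2$ on $\{r_*<|x|<2r_*\}$ is $o(F)$. Cut off $H$ and $\varphi$ on this annulus, and call the results $H_*,\varphi_*$. Then
$$
\int_B\langle T_1(h,\varphi),H\rangle=\int\langle T_1(H_*,\varphi_*),H_*\rangle+o(F).
$$
The pair $(H_*,\varphi_*)$ is an infinitesimal deformation of the round metric $U^{4/(n-2)}dx^2$. By the equation for $v$, its linearized scalar curvature $R'$ is $o(\sqrt F)$ in $H^{-1}(S^n)$.

Write $H_*=H^{TT}+\cD Y_*$ on the sphere, with $H^{TT}$ transverse-traceless and $\|Y_*\|_{H^2}\ls\sqrt F$. By the Bianchi identity, the pairing of $T_1$ with $\cD Y_*$ is a multiple of $\int R'\dv Y_*=o(F)$. Lie derivatives and conformal deformations do not contribute to the pairing with $H^{TT}$. On transverse-traceless tensors, the linearized trace-free Ricci tensor of the unit sphere is $\frac12(\nabla^*\nabla+2)$. So that pairing is $\gs\|H^{TT}\|_{H^1(S^n)}^2$. By Hardy's inequality, and \eqref{korn} on the dyadic annuli between $\e$ and $r_*$,
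$$
\|H^{TT}\|_{H^1(S^n)}^2\gs\int_{B_{r_*}}\frac{U^2\,|H-\cD Y_*|^2}{(\e+|x|)^2}\gs F-\e^{n-2}.
$$

Near $\partial B$, the functions $\e^{-\kappa}v$ converge smoothly to a positive multiple of the Green function with pole $b_\infty$. So the boundary term in \eqref{expand} is $\ell\e^{n-2}(\mathsf m(r_0)+o(1))$ for some number $\mathsf m(r_0)$, and
$$
c(n)^{-1}P\ge\ell\,\big(c(F-\e^{n-2})+\mathsf m(r_0)\e^{n-2}-Cr_0^{1/2}F-o(F)\big).
$$
If $\e^{n-2}/F\to0$, this is a contradiction for small $r_0$. Otherwise all $H_j(b_\infty)$ vanish. Then $G(b_\infty,\cdot)^{4/(n-2)}g$ is scalar-flat and, in the coordinates $y=x/|x|^2$, asymptotically flat of order greater than $\kappa$. Its mass is a positive multiple of $-\lim_{R\to\infty}\int_{|y|=R}{\rm Ric}(y\cdot\partial_y,\nu)$, by \cite{MT}. Hence $\mathsf m(r_0)$ tends to a positive multiple of the mass as $r_0\to0$. The mass is positive because $M$ is not the conformal sphere, and we again have a contradiction.
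\end{proof}

\section{Bubbles and their interactions}\label{szones}

In this section we cut the bubbles out of $\Sigma$. All estimates are independent of the number of bubbles.

For $z=(\xi,t)\in M\times(0,\infty)$ put $u_z(y)=t^\kappa u(\exp_\xi(ty))$, and
$$
\dist(z,z')=\log\frac{\max(t,t',d(\xi,\xi'))}{\min(t,t')}.
$$
We apply this also to points of $\Sigma$, through $\zeta\mapsto(x,r)$. Points are \emph{separated} if $\dist\ge1$.

Let $\delta_0$ be small. In this section $o(1)$ refers to $\delta_0\to0$. Choose a maximal separated family of points $z_a=(\xi_a,t_a)$ with $t_a\le\delta_0$ and $\|u_{z_a}-U\|_{L^1(B_{1/\delta_0})}\le\delta_0$. Their mutual distances tend to infinity as $\delta_0\to0$. With $U_a=U_{\xi_a,t_a}$, define
\begin{gather*}
J_a=t_a^{n-2}+\int U_a^p\,G\big((u^p-(2U_a)^p)_+\big),\qquad R_a=J_a^{-1/(n-3/2)},\\
s_a=t_a^{-\kappa}R_a^{2-n},\qquad Z_a=\{\zeta\in\Sigma:s_a<s<2U_a(x)\}.
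\end{gather*}
We call $Z_a$ a \emph{zone}, and its part with $s>t_a^{-\kappa}$ its \emph{core}. Put $v_a=v_{Z_a}$ and $\psi_a=u-v_a$. The zone has radius $\ls R_at_a\le t_a^c$.

When studying one zone we rescale so that $\xi_a=0$ and $t_a=1$, except in the term $t_a^{n-2}$. We then sum over dyadic $R$ with $1\le R\ls R_a$. The levels $s\sim R^{2-n}$ of the zone lie over $B_{CR}$, have $r\sim R^2$, and have density $\ls R^{-n-2}$. Note that $J_aR^{n-2}\ls R_a^{-1/2}=J_a^c$.

\begin{lem}\label{zones}
We have $J_a=o(1)$, and the zones are disjoint. Moreover:
\begin{enumerate}
\item $v_a\ls U_a$ on $M$, and $v_a=(1+o(1))U_a$ on $B_{CR_a}$;
\item $R^{-n}\int_{B_R}(\psi_a+R|\nabla\psi_a|)\ls J_a$ for $R\ge1$, and $J_a\ls t_a^{n-2}+\int_{\rm core}\psi_a\,d\zeta$;
\item for $R\ls R_a$, the set $E_R=B_{CR}\cap\{\psi_a>cR^{2-n}\}$ satisfies
$$
R^{-n}|E_R|\ls(J_aR^{n-2})^{\frac n{n-2}},\qquad R^{-n}\int_{E_R}(R^{2-n}+\psi_a+R|\nabla\psi_a|)\ls J_a^{1+c};
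$$
\item Proposition \ref{one} applies to $v=v_a$, with $\vartheta^2\ls J_a^{1+c}$.
\end{enumerate}
\end{lem}

\begin{proof}
By the equation, $u_{z_a}^p\to U^p$ weakly as $\delta_0\to0$. Also $\min(u_{z_a},2U)^p\to U^p$ by dominated convergence. Together with \eqref{univ}, this gives $J_a=o(1)$ and (1).

The function $\psi_a$ is the sum of the potential appearing in $J_a$ and of $G(\min(u,2U_a,s_a)^p)\ls R_a^{-n}\le J_a^{1+c}$. The potentials of $U_a^p$ and of the core are comparable to $U_a$, and they dominate that of $R^{-n}1_{B_R}$. This gives (2). Now (3) follows from the weak $L^{n/(n-2)}$ bound for potentials, the weak $L^{n/(n-1)}$ bound for their gradients, and H\"older's inequality.

The density $\mu$ of $Z_a$ satisfies $|\mu-v_a^p|\ls U_a^p\min(1,\psi_a/U_a)+s_a^p$ on $B_{CR_a}$, and $|\mu-v_a^p|\ls U_a^p$ outside. Hence
$$\vartheta^2\ls\sum_RR^{-n-2}(J_aR^{n-2})^{1+c}+R_a^{-n-2}\ls J_a^{1+c}.$$

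For disjointness, return to the original units and let $a\ne b$, $t_b\le t_a$. On most of $B(\xi_a,t_a)$ we have $U_b=o(u)$, so $J_b\gs t_b^\kappa U_a(\xi_b)$. This implies $R_bt_b=o(t_a+d(\xi_a,\xi_b))$. So over $Z_b$ we have $U_a\ls U_a(\xi_b)\ls t_b^{-\kappa}J_b=o(s_b)$.
\end{proof}

Let $b_a,\e_a,F_a$ be the quantities of Proposition \ref{one} for $v_a$, and put $\ell_a=\ell(\e_a)$.

A point of $\Sigma$ is \emph{free} if it lies in no zone. A pair $(\zeta,\zeta')$ is \emph{split} if its points do not lie in the same zone. Let $\psi_\zeta$ be the potential of the points split from $\zeta$. It equals $u$ if $\zeta$ is free and $\psi_a$ if $\zeta\in Z_a$. By Lemma \ref{zones}(1), every split pair satisfies
\begin{equation}\label{key}
s'\ls\psi_\zeta(y),
\end{equation}
unless $\zeta\in Z_a$ and $s'\le\min(s_a,CU_a(y))$. We call the exceptions \emph{tail pairs}. In rescaled units, the tail levels $s'\sim R^{2-n}$, $R\gs R_a$, contribute at most $CR^{1-n}$ to $\int(1+r'/d)G\,d\zeta'$. Note that $R_a^{1-n}=J_aR_a^{-1/2}$.

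In the next two lemmas, $A>0$ is a nondecreasing function with $t^{-\alpha}A(t)$ nonincreasing.

\begin{lem}\label{carrier}
For any $\Sigma'\subset\Sigma$,
$$
\iint_{\spl,\ \zeta\in\Sigma',\ r\le r'}A(\sigma)\frac{r'}dG\ \ls\iint_{\spl,\ \zeta\in\Sigma'}A(\sigma)G+\sum_{Z_a\cap\Sigma'\ne\emptyset}A(t_a)J_a .
$$
\end{lem}

\begin{proof}
Tail pairs give the last term, and pairs with $d\ge r'$ need no argument. Fix $\zeta$ and a dyadic $t$. By \eqref{key}, the remaining pairs with $r'\sim t$ contribute
$$
\ls A(t)\,t^{-\kappa-1}\int_{B(x,t)\cap\{\psi_\zeta\gs t^{-\kappa}\}}d^{1-n}\,dy .
$$
Let $\psi^t$ be the part of $\psi_\zeta$ generated outside $B(x,2t)$. It is comparable to $\psi^t(x)$ on $B(x,t)$.

Suppose $\psi^t(x)\le ct^{-\kappa}$. Then $t^{-\kappa}\ls\psi_\zeta-\psi^t$ on the domain of integration. Since $\int d(x,y)^{1-n}G(y,y')\,dy\ls d(x,y')G(x,y')$, the contribution is $\ls A(t)\int_{\spl,\,d<2t}(d/t)G\,d\zeta'$. The sum over $t$ is $\ls\int_\spl A(d)G\,d\zeta'$.

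Each other $t$ contributes $\ls A(t)t^{-\kappa}$. These terms decrease geometrically, and the first is $\ls A(t)\psi^t(x)\le\int_\spl A(\sigma)G\,d\zeta'$.
\end{proof}

For $z=(\xi,t)$, let $\theta(z)$ be $t^{-\kappa}$ times the measure of the set of free points with $d(x,\xi)<t$ and $t/2<r\le t$. A split pair is \emph{$D$-near} if $\dist(\zeta,\zeta')\le D$.

\begin{lem}\label{near}
The integral of $A(\sigma)G$ over the $D$-near pairs with $\zeta\in Z_a$ is $\ls e^{CD}A(t_a)J_a^{1+c}$. If $\zeta$ is free and $\theta\le\theta_0$ within distance $D+1$ of $\zeta$, then the integral of $G$ over the free points $D$-near to $\zeta$ is $\ls e^{CD}\theta_0^{2/n}u(x)$.
\end{lem}

\begin{proof}
For any set $E$ we have $\int_EG(x,y)\,dy\ls|E|^{2/n}$. This gives the second assertion, since $s<u(x)$. It also gives $\int_EG(x,y)\psi_a(y)\,dy\ls|E|^{2/n}\psi_a(x)$, because
$$G(x,y)G(y,y')\ls G(x,y')\,(G(x,y)+G(y,y')).$$
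Let $\zeta\in Z_a$. Tail pairs are estimated as above. For the others, $y$ lies in $E=B(x,e^Dr)\cap\{\psi_a\gs e^{-\kappa D}s\}$, and $|E|\ls e^{CD}r^nJ_a^c$ by Lemma \ref{zones}(2). Their potential at $x$ is $\ls e^{CD}s^{p-1}\int_EG\psi_a\ls e^{CD}J_a^c\psi_a(x)$. Now integrate over $Z_a$.
\end{proof}

The next lemma says that a variation of bounded size has almost no effect on a zone.

\begin{lem}\label{zoneid}
Suppose that on $Z_a$, in rescaled units,
$$
r^{-1}\Big(|X|+\int|w||I|\,de\Big)+|\dv\V|+|\lambda|\le A_0r^\alpha .
$$
Then
$$
P_{Z_a}(\V)=-\int_{Z_a}(V\cdot\nabla\psi_a+\kappa\lambda\psi_a)\,d\zeta+O(A_0J_a^{1+c}).
$$
The levels $s\sim R^{2-n}$ contribute $O(A_0J_aR^{-1/2})$ to the integral. In particular $|P_{Z_a}(\V)|\ls A_0J_a$.
\end{lem}

\begin{proof}
The bound on the integral follows from Lemma \ref{zones}(2). It remains to estimate $\int_{Z_a}(V\cdot\nabla u+\kappa\lambda u+l)$.

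Apply \eqref{level} to $\V$ times a cutoff function of $U_a/s$ that equals $1$ on $[0.6,\infty)$ and $0$ on $[0,0.5]$. At points of $Z_a$ where the cutoff is not $1$, we have $1+|x|\sim R$ and $x\in E_R$. By Lemma \ref{zones}(3),
$$
\Big|\int_{Z_a}\big(V\cdot\nabla u+(u-s)\dv\V\big)\Big|\ls A_0\sum_RR^{2\alpha-1}J_a^{1+c}.
$$
Now use \eqref{exact}. The boundary term at $s=2U_a$ is supported in the sets $E_R$ and is $O(A_0J_a^{1+c})$. The one at $s=s_a$ is $\ls A_0R_a^{2\alpha}(R_a^{-n}+J_aR_a^{-2})\ls A_0J_a^{1+c}$.
\end{proof}

Call a pair of intervals \emph{pure} if $I\times\{s\}$ and $I'\times\{s'\}$ lie in the same zone. Put $\hat\sigma=\sigma+|I|+|I'|$.

\begin{lem}\label{mixed}
In rescaled units,
$\displaystyle\iint_{Z_a\times Z_a}\int1_{\rm not\ pure}\ \hat\sigma^{1+\alpha}d^{1-n}\,de\ls J_a^{1+c}$.
\end{lem}

\begin{proof}
By symmetry, assume that $I$ leaves the zone, and let $s\sim R^{2-n}$. If $U_a(x)<0.6s$, then $1+|x|\sim R$ and $x\in E_R$. Otherwise $I$ crosses the shell $\{0.5s<U_a<0.55s\}$ inside $E_R$, and the set of such $e$ has measure $\ls R^{-n}|E_R|$. Apply H\"older's inequality in $e$ with \eqref{mom}, and note that
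$$
\tfrac n{n-2}\big(1-\tfrac{2(1+\alpha)}{n+1}\big)>1,\qquad \int_{Z_a}\sigma^{1+\alpha}d^{1-n}\,d\zeta'\ls R^{2+2\alpha}(1+|x|)^{1-n}.
$$
In both cases, Lemma \ref{zones}(3) bounds the contribution of these levels by $CR^{1-n+2\alpha}(J_aR^{n-2})^{1+c}\ls R^{2\alpha-1}J_a^{1+c}$.
\end{proof}

\section{Symmetrization estimates}\label{ssym}

We now construct the main variation and apply Lemma \ref{poh} to it.

Fix an admissible triple $(\xi,\rho,\Lambda)$. We use parameters $\eta$, $\gamma\le\alpha/2$, $\delta$, $\delta_1$, each small in terms of the preceding ones, and we take $\rho$ small in terms of $\eta$. In this section, constants other than $c_0,c_1,C_0$ may depend on $\eta$, but not on the other parameters. Put
$$
\Sigma(\rho)=\{\zeta\in\Sigma:|x|<\rho,\ r<\delta^2\rho\},\qquad A(t)=\Lambda+\gamma\eta L\,(\min(t,\rho)/\rho)^\gamma .
$$
We choose $\delta_1$ so that
\begin{equation}\label{deep}
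\delta^{-2}\ell(t)\le A(t)\,(\delta^2\rho/t)^\alpha\qquad\text{for }t\le2\delta_1\rho .
\end{equation}

Let $\chi$ be a radially nonincreasing cutoff, equal to $1$ on $B_{2\rho}$ and supported in $B_{3\rho}$. Let $\tilde\chi$ be a cutoff equal to $1$ on $B_{3\rho}$ and supported in $B_{4\rho}$. Define
\begin{gather*}
\tilde X_r=\chi X_r,\qquad \tilde Q_r=\chi Q_r+L\,x\otimes\nabla\chi,\\
\lambda_r=\chi\ell(r)+\eta\tilde\chi\big(\ell(r)+L-L(r/\rho)^\gamma\big),\qquad N_r=\lambda_r-{\rm sym}_g\,\tilde Q_r .
\end{gather*}
We have $Q_r\le\ell(r)$, $x\otimes\nabla\chi\le0$ and $g_{ij}=\delta_{ij}+O(\rho)$. Therefore
$$\tfrac\eta2\tilde\chi\ell(r)\le N_r\le C\tilde\chi\ell(r).$$
So we can write $N_r=\int w_r(x,e)\,\Pi_e\,de$, where $\Pi_e$ is the $g$-orthogonal projection onto $\R e$ and $w_r\sim\tilde\chi\ell(r)$. For $w_r$, take the law of the direction of a Gaussian vector with covariance $N_r$, weighted by its squared length. By Proposition \ref{field}, for $r\le2\delta\rho$,
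\begin{equation}\label{data}
|\nabla\tilde X_r-\tilde Q_r|+|\partial_r\tilde X_r|+r|\nabla_{x,r}(\tilde Q_r,\lambda_r,w_r)|+\ell(r)(r/\rho)^{1/2}\ls A(r).
\end{equation}
Our variation is
$$
\V=(\tilde X_r,\ w_r1_{|I|\le\rho},\ \lambda_r)\quad\text{for }r<\delta^2\rho,\qquad \V=0\quad\text{otherwise}.
$$
By \eqref{mom} and \eqref{data}, $\dv\V=n\lambda_r+O(A(r))$ and $|l|\ls A(r)u$ for $r<\delta^2\rho$. The jump of $\lambda$ gives $l$ a singular part $-\kappa p\lambda_rs_0^p(u-s_0)\,dv_g$ on the level $s_0=(\delta^2\rho)^{-\kappa}$.

Let $\chi_0$ be a cutoff equal to $1$ on $[0,\delta\rho]$ and to $0$ beyond $2\delta\rho$. With $\tilde\sigma=\max(\bar r,d(m,m'))$, put
$$
\Theta=\chi_0(d)\,1_{\bar r<\delta^2\rho},\qquad \omega=w_{\tilde\sigma}(m,e)\,\chi_0(\tilde\sigma)\,1_{\bar r<\delta^2\rho}\,1_{|I|,|I'|\le\rho}.
$$

\begin{lem}\label{pair}
We have
$$
\Theta(k+k')=\fs[\omega]+\kappa\Theta G\,\big[(\lambda_r-\lambda_\sigma)(x)+(\lambda_{r'}-\lambda_\sigma)(y)\big]+O\big(A(\sigma)(1+\bar r/d)G\big).
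$$
All terms vanish unless $\zeta,\zeta'\in\Sigma(8\rho)$.
\end{lem}

\begin{proof}
Suppose $\Theta>0$, and freeze the data at $(x,\sigma)$. Both $x-m$ and $y-m'$ are parallel to $e$. So \eqref{mom} and \eqref{data} give
$$
V(\zeta)-V(\zeta')=(\tilde Q_\sigma+N_\sigma)(x-y)-\int w_\sigma\,\Pi_e(m-m')\,1_{|I|,|I'|\le\rho}\,de+O(A(\sigma)\sigma).
$$
The symmetric part of $\tilde Q_\sigma+N_\sigma$ is $\lambda_\sigma$. Also $|V|\ls1$, $\sigma\ell(\sigma)\ls1$, and
$$
(\nabla_x+\nabla_y)G=O(G),\qquad \nabla_xG=-2\kappa G\,d^{-2}(x-y)+O(G).
$$
This proves the formula with $w_\sigma(x,e)\chi_0(\sigma)$ in place of $w_{\tilde\sigma}(m,e)\chi_0(\tilde\sigma)$. By \eqref{data}, these two weights differ by $O(A(\bar r)(|I|+|I'|)/\bar r)$ whenever $\bar r<\delta^2\rho$. By \eqref{mom}, this causes an error of the stated size.
\end{proof}

Let $\mathcal A$ be the set of zones that meet $\Sigma(8\rho)$. We assume from now on that
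\begin{equation}\label{small}
t_a\le\delta_1\rho\quad\text{and}\quad\Lambda\le\delta_1\ell_a\qquad\text{for all }a\in\mathcal A .
\end{equation}
Let $c_1=c_1(n)$ be smaller than the exponents $c$ in Section \ref{szones} and in the next proof. A zone is of \emph{type I} if $\ell_aJ_a^{c_1}\le1$, and of \emph{type II} otherwise. Fix a length $r_1$, depending only on the atlas, such that shorter intervals near $\xi$ stay in the chart. Put
$$
\omega_a=0\quad\text{(type I)},\qquad \omega_a=w_{\e_a}(b_a,e)\,1_{|I|,|I'|\le r_1}\quad\text{(type II)}.
$$
Let $\omega^*=\omega_a$ on the pure pairs of $Z_a$, $a\in\mathcal A$, and $\omega^*=\omega$ on all other pairs. By Lemma \ref{steiner},
$$
\cS:=\frac12\iint_{\Sigma\times\Sigma}\fs[\omega^*]\ge0 .
$$

\begin{lem}\label{diag}
There are $c_0,C_0>0$, independent of $\eta$, such that for $a\in\mathcal A$,
$$
P_{Z_a}(\V)\ge(c_0\chi-C_0\eta\tilde\chi)(b_a)\,\ell_aF_a+\frac12\iint_{Z_a\times Z_a}\fs[\omega^*]-CA(t_a)J_a .
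$$
\end{lem}

\begin{proof}
We drop the index $a$ and freeze the data at $(b,\e)$. Let $Y$ be the vector of Proposition \ref{field}(3), and let $\Omega$ be the $g$-skew part of $\tilde Q_\e(b)$. Then $|\Omega|\le\eta\tilde\chi(b)\ell$. Write $\V=\Xi+\V^N+\V^\flat$, where
$$
\Xi=\Xi(\chi(b)Y,\lambda_\e(b),\Omega),\qquad \V^N=\big(-N_\e(b)(x-b),\ w_\e(b,e)1_{|I|\le r_1},\ 0\big).
$$
On the zone, the vector field of $\Xi+\V^N$ is $\tilde X_\e(b)+\tilde Q_\e(b)(x-b)+O(\Lambda r)$. So $\V^\flat$ satisfies the hypothesis of Lemma \ref{zoneid} with $A_0\ls A(\e)$. This follows from \eqref{data} for $r<\delta^2\rho$, and from \eqref{deep} for the other levels. Hence $|P_Z(\V^\flat)|\ls A(\e)J$.

\emph{Type I.} Here $\ell J^{1+c}\le J$. Proposition \ref{one}, Lemma \ref{zones}(4) and \eqref{small} give
$$P_Z(\Xi)\ge(c_0\chi-C_0\eta\tilde\chi)(b)\,\ell F-CJ.$$
By Lemma \ref{mixed}, $\iint_{Z\times Z}\fs[\omega^*]=O(\ell J^{1+c})$. By Lemma \ref{zoneid}, it remains to show that $\int_Z|V^N||\nabla\psi|\ls\ell J^{1+c}$.

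Use rescaled units, and let $K$ be a small power of $1/J$. The levels with $R>K$ contribute $O(\ell JK^{-1/2})$. On $B_{CK}$ we have $|v-U_{b,\e}|\ls J^c$, by the $H^1$ bound of Proposition \ref{one} and the boundedness of $\nabla v$. Also $u\ge v$, and $u\le v+J^{1/2}$ outside a set of measure $\ls K^nJ^{1/2}$. So, outside a set of $(\zeta,e)$ of measure $\ls J^c$, the ends of $I$ are within $CJ^c$ of the ends of a chord of the ball $\{U_{b,\e}>s\}$. For such intervals $|\Pi_e(m-b)|\ls J^c$.

Apart from intervals longer than $r_1$, we have $V^N=-\int w_\e\,\Pi_e(m-b)\,de$. Thus $V^N$ has $L^{2n}$ norm $\ls\ell J^c$ on the levels with $R\le K$. Since $\nabla\psi$ has norm $\ls J$ there for the conjugate exponent, the estimate follows.

\emph{Type II.} Here $J>\ell^{-1/c_1}$, so $\sigma\ls\ell^C\e$ on $Z\times Z$. By \eqref{crude}, $|P_Z(\Xi)|+\ell F\ls\ell\e\ls J$. The data of $\V^N$ are constant, so the computation of Lemma \ref{pair} gives $k+k'=\fs[\omega_a]+O(\ell\sigma^2d^{1-n})$ and $l=O(\ell ru)$. Hence
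$$P_Z(\V^N)=\frac12\iint_{Z\times Z}\fs[\omega_a]+O(\ell^C\e),$$
and $\ell^C\e\ls J$. Finally, $|\omega-\omega_a|\ls A(\e)(\hat\sigma/\e)^\alpha$ by \eqref{data} and \eqref{deep}. By Lemma \ref{mixed}, replacing $\omega_a$ with $\omega^*$ costs $O(A(\e)J)$.
\end{proof}

Let $\mathcal T$ be the sum of $\iint_\spl(1-\Theta)k$ and of the integral of the singular part of $l$ over the free points.

\begin{prop}\label{basic}
Under \eqref{small},
$$
\sum_{a\in\mathcal A}(c_0\chi-C_0\eta\tilde\chi)(b_a)\,\ell_aF_a+\cS+\kappa\iint_\spl\Theta\,(\lambda_r-\lambda_\sigma)(x)\,G+\mathcal T\le C\mathcal E,
$$
where
$$
\mathcal E=\iint_{\spl,\ \zeta\in\Sigma(9\rho)}A(\sigma)G+\sum_{a\in\mathcal A}A(t_a)t_a^{n-2}.
$$
\end{prop}

\begin{proof}
By Lemma \ref{poh},
$$0=\sum_aP_{Z_a}(\V)+\iint_\spl k+\int_{\rm free}l .$$
Apply Lemmas \ref{pair} and \ref{diag}, and bound the term with $\bar r/d$ by Lemma \ref{carrier}. At a free point, the regular part of $l$ is $\ls A(r)u\le\int A(\sigma)G\,d\zeta'$. Finally $\sum_{\mathcal A}A(t_a)J_a\ls\mathcal E$, by Lemma \ref{zones}(2).
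\end{proof}

\section{Global blowup analysis}\label{sglobal}

The first application of Proposition \ref{basic} shows that only bubbles appear at small scales.

\begin{prop}\label{global}
If $\delta_0$ is small enough, there is $C$ such that every solution satisfies
\begin{equation}\label{bound}
\sum_a\ell_aF_a+\iint_\spl\big(1+\log(\sigma/r)\big)G\le C .
\end{equation}
For any sequence of solutions and of points $z=(\xi,t)$ with $t\to0$, a subsequence of $u_z$ converges in $L^1_{loc}$ to zero or to a bubble. Moreover, $J_a\to0$ as $t_a\to0$ and $\theta(z)\to0$ as $t\to0$, uniformly in $u$.
\end{prop}

\begin{proof}
Every triple with small $\rho$ and $\Lambda=2L$ is admissible. Cover $M$ by balls of radius $\rho$ whose multiples have bounded overlap. Choose $\eta$ so small that, in the sum over the cover, the terms $C_0\eta\tilde\chi$ are absorbed by the terms $c_0\chi$. Then fix $\gamma,\delta,\delta_1,\rho$. Condition \eqref{small} holds for small $\delta_0$.

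By \eqref{univ}, $\mathcal T\ge\kappa\iint_\spl(1-\Theta)\lambda G-C$. Add the inequalities of Proposition \ref{basic} over the cover, and write $\cS$ for the sum of the corresponding terms. We get
\begin{equation}\label{sum}
\mathcal L:=\sum_a\ell_aF_a+\cS+\iint_\spl\log(\sigma/r)\,G\le C_1(1+\mathcal I),
\end{equation}
where $\mathcal I=\iint_\spl G+\sum_at_a^{n-2}$ and $C_1$ does not depend on $\delta_0$. We must absorb $\mathcal I$. The obstacle is formed by the regions where $u_z$ is close neither to zero nor to a bubble.

Given $z$ and $K$, rescale so that $z=(0,1)$. Let $\mathfrak a_K(z)$ be the integral of $\langle m-m',\hat e\rangle^2$ over all $(\zeta,\zeta',e)$ with $I,I'\subset B_K$, $s\ge1/K$ and $1/K\le s'\le K$, omitting the pure pairs of type I. By Lemma \ref{steiner}, any separated family of points $z=(\xi,t)$ with small $t$ satisfies
\begin{equation}\label{asym}
\sum_z\ell(t)\,\mathfrak a_K(z)\le C(K)\,\cS .
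\end{equation}

Recall that the \emph{Fowler solutions} are the singular positive radial solutions $u_F$ of $-\Delta u=u^p$ on $\R^n\setminus\{0\}$ (see \cite{CGS}). For them $\hat u=|x|^\kappa u_F$ is a periodic function of $\log|x|$, and
$$
\cH=\tfrac12(\hat u')^2-\tfrac12\kappa^2\hat u^2+\tfrac1{p+1}\hat u^{p+1}
$$
is a negative constant. As $\cH\to0$, the peaks of $\hat u$ converge to bubbles.

\smallskip
{\bf Claim 1:} If $t\to0$ and $\mathfrak a_K(z)\to0$ for every $K$, then a subsequence of $u_z$ converges to zero, to a bubble, or to a translate of a Fowler solution.

By \eqref{univ}, we may assume that $u_z\to u_\infty$ in $L^1_{loc}$ and $u_z^p\to\mu$ weakly, where $u_\infty$ is the Newtonian potential of $\mu$. Suppose $u_\infty\ne0$. If some $z_a$ of type I stays at bounded distance from $z$, then $J_a\to0$ and $u_\infty$ is a bubble. Otherwise $|m-m'|\to0$ on the omitted pairs, so they can be restored.

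Given a direction $e$, we can then choose directions converging to $e$ along which $\langle m,\hat e\rangle$ converges locally in measure to a constant. By \eqref{mom}, we can also keep the ratios $|I|/r$ tight. Hence $\mu$ is a superposition of uniform measures on bounded, possibly degenerate, intervals parallel to $e$ and centered on one hyperplane orthogonal to $e$. The defect $\mu-u_\infty^p$ comes from levels with $r\to0$, so it is carried by that hyperplane.

The convolution of $\mu$ with a Gaussian decreases strictly away from each of these hyperplanes. So it has a unique maximum point, which lies on all of them. Thus $\mu$ is radial about this point, and the defect is an atom there. An atom would give $u_\infty\gs|x|^{2-n}$, contradicting $u_\infty^p\in L^1_{loc}$. So $u_\infty$ is a positive radial solution away from its center, and the claim follows.

\smallskip
Fowler solutions are not detected by $\cS$, and we treat them separately. Given $\cH_0>0$, a large $T$ and a small $\delta_2$, a \emph{block} is a set
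$$
\fB=\{\zeta\in\Sigma:e^{-T}t<r\le t,\ d(x,\xi)<K_0r\},\qquad t\in e^{-T\mathbb N},\ t\le\delta_2,
$$
such that $\|u_{(\xi,t)}-u_F\|_{L^1(B_{1/\delta_2})}\le\delta_2$ for a Fowler solution with $\cH\le-\cH_0$. Here $K_0=K_0(n)$ is chosen so that $\{u_F>s\}\subset B_{K_0r/2}$.

\smallskip
{\bf Claim 2:} If $\delta_2$ is small in terms of $\cH_0$ and $T$, then each block and each variation $\V$ of the cover satisfy
\begin{gather*}
\int_\fB\int_{\Sigma\setminus\fB}(1+\bar r/d)G\le C,\\
P_\fB(\V)\ge\frac12\iint_{\fB\times\fB}\fs[\omega]+|S^{n-1}|\,\chi(\xi)\,\cH_0T-C,
\end{gather*}
where $C$ does not depend on $\cH_0$ or $T$.

Put $\e=e^{-T}t$ and let $\delta_2\to0$. After rescaling, $u\to u_F$ in $W^{1,1}_{loc}$ and $u^p\to u_F^p$ weakly. In the limit, $\Sigma\setminus\fB$ consists of the levels beyond the two ends of the block. By \eqref{univ}, their interaction with the levels of scale $r$ in the block is $\ls(r/t)^\kappa+(\e/r)^\kappa$. This gives the first bound.

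Since $u$ is a potential, $\liminf u\ge u_F$ locally uniformly away from $\xi$. So the intervals converge in measure to chords of balls, and $\Pi_e(m-\xi)\to0$ in measure. Freeze the data at $(\xi,\e)$, and subtract $\Xi$ and $\V^N$ as for a zone of type II. They contribute $\frac12\iint_{\fB\times\fB}\fs[\omega]+o(1)$. What remains of $\V$ is the sum of four variations, the first three having their data evaluated at $\xi$:
\begin{itemize}
\item The variation of the form $\V^N$ built from $N_r-N_\e$ and $w_r-w_\e$. It contributes $o(1)$, since its velocity and divergence tend to zero.
\item A rotation about $\xi$, depending on $r$. It contributes $o(1)$, by symmetry.
\item The dilation $(\lambda_r-\lambda_\e)\cdot(x-\xi,0,1)$.
\item A variation with $|V|/r+|\dv\V|+|\lambda|\le C$, by \eqref{data}. It contributes $O(1)$, by the proof of Lemma \ref{zoneid} and the first bound.
\end{itemize}

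In the limit, $k+k'=0$ for a constant dilation. So the third variation is equivalent to a superposition, with density $\dot\lambda\in[\chi(\xi),C]$ with respect to $dr/r$, of unit dilations of the levels above $s$. Up to $O((r/t)^\kappa+(\e/r)^\kappa)$, each of these contributes
$$
\int(u_F^p-s^p)_+\,(x\cdot\nabla+\kappa)v_s\,dx-\kappa ps^p\int(u_F-s)_+\,dx,
$$
where $v_s$ is the potential of $\min(u_F,s)^p$. Let $\{u_F>s\}=B_R$, $a=R|u_F'(R)|$ and $b=s^pR^2/n$. Then
\begin{gather*}
v_s=s-\frac{a-b}{n-2}+\frac b2-\frac{s^p|x|^2}{2n}\ \text{ on }B_R,\qquad \int(u_F^p-s^p)_+=|S^{n-1}|R^{n-2}(a-b),\\
\int(u_F-s)_+=\int_{B_R}u_F^p\,\frac{R^2-|x|^2}{2n}.
\end{gather*}
The contribution is therefore
$$
|S^{n-1}|R^{n-2}\Big(\kappa sa-\frac{a^2}2-\frac{R^2s^{p+1}}{p+1}\Big)=-|S^{n-1}|\,\cH\ge|S^{n-1}|\,\cH_0 .
$$
This proves Claim 2.

\smallskip
Choose a maximal disjoint family of blocks, and let $\mathfrak n$ be their number. A zone that meets a block has $R_a\le C(\cH_0)$. Indeed, at a common point, the mean of $u$ over $B(x,Kr)$ is at least $c(\cH_0)K^{-\kappa}s$, while that of $v_a$ is $\ls K^{2-n}s$. For suitable $K=K(\cH_0)$, Lemma \ref{zones}(2) then gives $s_a\le C(\cH_0)t_a^{-\kappa}J_a$.

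For the moment we discard such zones. We no longer count points of blocks as free, or pairs within one block as split. Repeating the proof of Proposition \ref{basic}, with Claim 2 for the blocks, turns \eqref{sum} into
$$
\mathcal L+\cH_0T\,\mathfrak n\le C_1(1+\mathcal I+\mathfrak n).
$$

We now choose $D$, $\theta_0$, $\delta_0$, $\cH_0$, $T$, $\delta_2$, in this order. Call $z$ \emph{heavy} if $\theta(z)>\theta_0$, and let $\mathfrak h$ be the size of a maximal separated family of heavy points. We divide $\mathcal I$ as follows.
\begin{itemize}
\item Pairs that are not $D$-near contribute at most $2\mathcal L/D$, and $\sum t_a^{n-2}\ls\mathcal L/\ell(\delta_0)$.
\item Pairs with a point in a block contribute $O(\mathfrak n)$.
\item Near pairs with a point in a zone, and near pairs of free points with no heavy point within distance $D+1$, contribute at most $\mathcal I/2$. This follows from Lemma \ref{near} and $\sum J_a\ls\mathcal I$.
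\item The other near pairs contribute at most $C(D)\mathfrak h$.
\end{itemize}
Hence
\begin{equation}\label{sum2}
\mathcal L+\mathcal I+\cH_0T\,\mathfrak n\le C(D)(1+\mathfrak n+\mathfrak h).
\end{equation}

\smallskip
{\bf Claim 3:} There are $K,c>0$ such that every heavy $z$ of small scale either satisfies $\mathfrak a_K(z)\ge c$ or lies within distance $C(\cH_0)$ of one of the two ends of a block.

Otherwise Claim 1 applies to a sequence of counterexamples, and the limit is not zero. If the limit has $\cH<-\cH_0$, then $z$ is at bounded distance from a block, by maximality. If not, and $\cH_0$ is small in terms of $\delta_0$, then $z$ is within distance $C(\theta_0)$ of some $z_a$. This zone must have been discarded, since otherwise Lemma \ref{zones}(3) would give $\theta(z)\le\theta_0$. So in either case $z$ is within distance $C(\cH_0)$ of a block. But if $\delta_2$ is small, then $\theta\le\theta_0$ at such points, except near the ends of the block. This proves the claim.

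\smallskip
The heavy points near ends of blocks number at most $C(\cH_0)\mathfrak n$, and they are absorbed in \eqref{sum2} when $T$ is large. By \eqref{asym}, the other heavy points of sufficiently small scale are absorbed by $\cS$. Only boundedly many remain. Thus $\mathcal L+\mathcal I+\mathfrak n\le C$.

Now \eqref{asym} shows that Claim 1 applies to every sequence with $t\to0$. A Fowler limit would make $\mathfrak n$ or $\mathcal I$ unbounded, so every limit is zero or a bubble. In particular, the scales of the blocks are bounded below. Removing the blocks and restoring the discarded zones therefore changes our sums by a bounded amount. This proves \eqref{bound}.

Finally, if $u_z$ converges to a bubble, then some $z_a$ stays at bounded distance from $z$. The proof of Lemma \ref{zones} shows that $J_a\to0$, and then $\theta(z)\to0$. If $u_z\to0$, it is clear that $\theta(z)\to0$.
\end{proof}

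\section{Local blowup analysis}\label{slocal}

From now on $\delta_0$ is fixed. The second application of Proposition \ref{basic} is a decay estimate. For a center $\xi$, put $\sigma_\rho=\min(\sigma,\rho)$ and
\begin{gather*}
W_\rho=1+\log(\sigma_\rho/r)+\eta\,\ell(\rho)(\sigma_\rho/\rho)^\gamma,\\
\cG(\rho)=\sum_{|b_a|<\rho,\ t_a<\delta^2\rho}\ell_aF_a+\iint_{\spl,\ \zeta\in\Sigma(\rho)}W_\rho\,G .
\end{gather*}
By the definition and \eqref{bound}, for small $\rho$,
\begin{equation}\label{trivial}
\cG(\rho)\le4\,\cG(16\rho),\qquad \cG(\rho)\ls\ell(\rho).
\end{equation}

\begin{prop}\label{decay}
Given $\tau>0$, there are $\eta,\gamma,\delta$ and $K$ such that $\cG(\rho)\le\tau\,\cG(16\rho)$ whenever
\begin{enumerate}
\item $(\xi,\rho,\Lambda)$ is admissible and $L\ge K\Lambda$;
\item $\|u_{(\xi,\rho)}\|_{L^1(B_K)}\le1/K$;
\item $J_a\le e^{-K\Lambda}$ and $\theta(z)\le e^{-K\Lambda}$ for all $z_a$ and $z$ whose scale and distance from $\xi$ are at most $e^{K\Lambda}\rho$.
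\end{enumerate}
\end{prop}

\begin{proof}
We write $o(1)$ for quantities that tend to zero as $K\to\infty$, the other parameters being fixed. Put $\cG'=\cG(16\rho)$. By (2), a zone with center in $B_{16\rho}$ and $t_a\ls\rho$ has $t_a=o(\rho)$. So \eqref{small} holds.

\smallskip
{\bf Claim 1:} With $D=\Lambda/\gamma$, the integral of $A(\sigma)G$ over the $D$-near pairs with $\zeta\in\Sigma(9\rho)$ and $\sigma\le\delta\rho$ is $o(1)\cG'$. Moreover, $\mathcal E\ls(\gamma+o(1))\cG'$.

By Lemma \ref{near}, Lemma \ref{zones}(2) and (3), the first integral is $\ls\Lambda e^{CD-cK\Lambda}\cG'$. In $\mathcal E$, the second summand of $A(\sigma)$ is $\ls\gamma W_{16\rho}$. So is the summand $\Lambda$ if $\sigma>\delta\rho$. If $\sigma\le\delta\rho$ and the pair is not $D$-near, then $\Lambda\le\gamma W_{16\rho}$ for the pair or for its reverse. Finally $A(t_a)t_a^{n-2}\ls(\gamma+o(1))\ell_aF_a$.

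\smallskip
{\bf Claim 2:} With a constant $C$ that may depend on $\eta$,
$$
\mathcal T\ge\kappa\iint_{\spl,\ r<\delta^2\rho}(1-\Theta)(\lambda_r-L\chi)(x)\,G-C(\delta^{1/2}+o(1))\cG'-C\mathcal E .
$$

First let $\bar r<\delta^2\rho$ and $d\ge\delta\rho$. We have $V=L\chi x+O(\Lambda\rho+L\delta^2\rho)$, and
$$
\chi(x)+\chi(y)-2\frac{\langle\chi(x)x-\chi(y)y,x-y\rangle}{|x-y|^2}=-\frac{(\chi(x)-\chi(y))(|x|^2-|y|^2)}{|x-y|^2}\ge0 .
$$
Use this for $d\le\rho^{1/2}$, and $|V|\ls L\rho$ for larger $d$. We obtain
$$
k+k'\ge\kappa G\big[(\lambda_r-L\chi)(x)+(\lambda_{r'}-L\chi)(y)\big]-C(\delta+o(1))LG .
$$
The error is acceptable because $W_{16\rho}\gs\eta L\delta^\gamma$ on these pairs.

Next let $r<\delta^2\rho\le r'$. Then $k\ge\kappa\lambda_rG-CL\rho\,d^{1-n}$. We estimate this error for all $\zeta$ in $\Sigma'=\{|x|<5\rho,\ r<\delta^2\rho\}$. If $y\notin B_{\rho/\delta}$, it is $O(\delta LG)$. The tail pairs of $Z_a$ contribute $\ls L\delta^{-2}R^{1-n}$, where $R=\max(R_a,(\delta^2\rho/t_a)^{1/2})$. This is $\ls A(t_a)J_a$ by \eqref{deep}.

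For the remaining pairs, rescale so that $\rho=1$. By \eqref{key}, their density at $y$ is $\ls f\psi_\zeta$, where $f=\min(u,s_0)^{p-1}1_{B_{1/\delta}}$. By (2), $\|f\|_{L^{2n}}=o(1)$. H\"older's inequality gives
$$
\int f(y)\,d(x,y)^{1-n}G(y,y')\,dy\le o(1)\min(1,d(x,y'))^{1/2}\,G(x,y').
$$
So these pairs contribute $o(1)\cG'$.

It remains to treat the singular part of $l$. By (2), the potential of $\Sigma\setminus\Sigma'$ is $o(s_0)$ on $B_{4\rho}$. Hence $(u-s_0)_+\le v_{\Sigma'}$ there. The singular part is thus at most $CL\rho\int_{\Sigma'}\int s_0^p\,d^{1-n}\,dy\,d\zeta$, the inner integral being over those $y\in B_{4\rho}$ for which $(y,s_0)$ is free. The estimate just given applies to it, and Claim 2 follows.

\smallskip
Insert both claims into Proposition \ref{basic}. All weights of $G$ on the left are then nonnegative. If $|x|<2\rho$ and $r<\delta^2\rho$, then
\begin{gather*}
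\lambda_r-\lambda_\sigma\ge\log(\sigma/r)+\eta L\big((\sigma/\rho)^\gamma-(r/\rho)^\gamma\big)\quad\text{where }\Theta>0,\\
\lambda_r-L\chi\ge\log(\rho/r)+\eta L .
\end{gather*}
So the weight is at least $cW_\rho$ whenever $\sigma_\rho\ge e^{1/\gamma}r$, with $c$ independent of the parameters. Any other split pair with $\zeta\in\Sigma(\rho)$ has $\sigma\le\delta\rho$. Either its reverse is of the kind just considered, with a larger $W_\rho$, or it is $(1/\gamma)$-near. In the latter case $W_\rho\ls A(\sigma)/\gamma$, and Claim 1 applies. We conclude that
$$
c\,\cG(\rho)\le\big(C_0\eta+C(\eta)(\gamma+\delta^{1/2})+o(1)\big)\cG' .
$$
Choose $\eta$, $\gamma$, $\delta$ and $K$, in this order.
\end{proof}

\section{Compactness theorem}\label{scomp}

We can now prove Theorem \ref{main}. Since $u=G(u^q)$, the maximum of $u$ is bounded below. By the Harnack inequality and Schauder estimates, it suffices to bound $u$ from above.

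\begin{proof}[Proof of Theorem \ref{main} for $q=p$]
Suppose that $\max u\to\infty$ along a sequence of solutions. Rescaling at a maximum point gives a nonzero limit, which is a bubble by Proposition \ref{global}. So there are zones $Z_*$, with centers $\xi$ and scales $t_*\to0$.

Pass to a subsequence along which all ratios of the numbers $1$, $\ell(\rho_k(\xi))$ and $\ell(t_*)$ converge in $[0,\infty]$. Grouping comparable numbers, we find a constant $B\ge2$ and sequences
$$
\Lambda_0=1,\ \Lambda_1,\ \dots,\ \Lambda_N=\ell(t_*),\qquad \Lambda_j/\Lambda_{j-1}\to\infty,
$$
such that no $\ell(\rho_k(\xi))$ lies in any of the intervals $(B\Lambda_{j-1},\Lambda_j/B)$.

\smallskip
{\bf Claim:} Let $1\le j\le N$ and $k>0$. Far enough along the sequence, $J_a\le e^{-k\Lambda_j}$ and $\theta(z)\le e^{-k\Lambda_j}$ for all $z_a$ and $z$ whose scale and distance from $\xi$ are at most $e^{-\Lambda_j/B}$.

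We use induction on $j$. Fix $\tau$, take the parameters of Proposition \ref{decay}, and let
$$
\Lambda=B\Lambda_{j-1},\qquad e^{-\Lambda_j/2B}\le\rho\le e^{-\Lambda_j/4B}.
$$
Hypothesis (1) eventually holds. So does (3), by Proposition \ref{global} if $j=1$ and by the induction hypothesis if $j>1$.

For any bubble, the number of scales $16^i$ at which the norm in (2) exceeds $1/2K$ is bounded in terms of $K$. By Proposition \ref{global}, (2) therefore holds for at least half of the scales $16^ie^{-\Lambda_j/2B}$ in our range. Use Proposition \ref{decay} at these scales and \eqref{trivial} at the others. If $\tau$ is small in terms of $k$ and $B$, we get
$$
\cG(e^{-\Lambda_j/2B})\le e^{-(k+1)\Lambda_j}.
$$
Up to a constant, the left side bounds the $J_a$ of the claim, by Lemma \ref{zones}(2). It also bounds the $\theta(z)$, because $\int_\spl G\,d\zeta'=u(x)>s$ at a free point. This proves the claim.

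\smallskip
Taking $j=N$ and $k=n$, we get $J_*\le t_*^n$. But $J_*\ge t_*^{n-2}$ by definition, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} for $q<p$]
Put $\tau=p-q$. When $\tau$ is bounded away from zero, the upper bound follows from the blowup argument of Gidas and Spruck \cite{GS}. For small $\tau$ we repeat the proof above, with the following changes.

(i) We take $d\zeta=dv_g\,d(s^q)$. The scaling exponent in $r$, $u_z$, $U_a$ and $s_a$ becomes $\kappa_q=\frac2{q-1}\ge\kappa$. The first bound in \eqref{univ} becomes $t^{n-2-\kappa_q}$, the other two become $t^{-\kappa_q}$, and \eqref{mom} still holds. The quantities $J_a$ and $\theta$ are computed after rescaling. An integral such as $P_Z$ or $\iint G$ at scale $t$ equals its rescaled value times $E(t)=t^{2(\kappa-\kappa_q)}$. So the terms belonging to a zone, a block or a heavy point of scale $t$ all carry the factor $E(t)$, which is at least $1$ for $t\le1$.

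(ii) In \eqref{exact}, $\kappa$ becomes $\frac n{q+1}=\kappa+\tau'$, where $\tau'\sim\tau$, and $\dot\lambda$ acquires a factor $1+O(\tau)$, which we include in $l$. We keep the definition of $k$. Lemma \ref{poh} then reads
$$
P_\Sigma(\V)+\tau'\int_\Sigma\lambda u\,d\zeta=0 .
$$
For our variations the new term is nonnegative. A zone with $b_a\in B_\rho$ contributes at least $c\tau\ell_aE(t_a)$ to it.

(iii) We replace $t_a^{n-2}$ by $t_a^{n-2}+\tau$ in $J_a$, $\mathcal E$ and $\mathcal I$. Then $R_a\le1/\tau$, so $R^\tau$ is bounded on a zone, and the dyadic sums of Section \ref{szones} change only by constants. Proposition \ref{one} is applied to $E(t_a)^{-1/2}v_a$, for which $\vartheta^2\ls J_a^{1+c}+\tau^2\ls J_a^{1+c}$. Lemma \ref{zoneid} acquires the error $\tau'\int_{Z_a}\lambda u=O(A_0J_a)$. This vanishes for $\V^N$, the only variation for which the sharper error term was used.

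Thus Proposition \ref{basic} holds with the term of (ii) added on the left. The new errors $A(t_a)\tau$ are absorbed by the new terms $\tau\ell_a$, just as $A(t_a)t_a^{n-2}$ was absorbed by $\ell_aF_a$.

In Section \ref{sglobal} we choose the upper bound for $\tau$ last. Then $E$ is almost constant over each block, and the limits in Claims 1--3 solve the critical equation. We obtain \eqref{bound} together with $\sum_a\tau\ell_a\le C$. Along a blowing-up sequence we have $\tau\to0$, so the other conclusions of Proposition \ref{global} hold as well. The zone at a maximum point gives $\tau\log\max u\le C$, so $E$ is bounded on the scales that occur. Section \ref{slocal}, with $F_a+\tau$ in place of $F_a$ in $\cG$, and the induction above now give the same contradiction.
\end{proof}

\end{document}
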